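\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\bM}{\mathbf M}
\newcommand{\Pc}{\mathbf P_{\!\mathrm c}}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\pf}{\noindent{\bf Proof.}\quad}
\newcommand{\epf}{\hspace*{\fill}{\bf\small Q.E.D.}\medskip}

\begin{document}

\begin{center}
{\bf\large GROUND STATES AND EXCITED STATES OF\\
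NONLINEAR SCHR\"ODINGER EQUATIONS\\
WITHOUT THE FERMI GOLDEN RULE ASSUMPTION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the cubic Schr\"odinger equation in $\R^3$, focusing or defocusing, with a smooth compactly supported potential having two bound states. We assume only that zero is a regular energy and is not a harmonic of the two eigenvalues. We prove that all small ground states are asymptotically stable in $H^1$, and that all small excited states are orbitally unstable, including the linearly stable ones. Earlier results of this kind assume a nonlinear Fermi golden rule. We show that for every such potential a golden rule holds at some finite order. To see this, we continue the radiation amplitudes along the ground state branch to a threshold and then onto the second sheet. There one of them has a logarithmic singularity whose coefficient can be computed.
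\end{abstract}

\section{Introduction}

We are concerned with the equation
\begin{equation}\label{nls}
i\partial_t\psi=H_0\psi+\la|\psi|^2\psi,\qquad H_0=-\Delta+V,\qquad \psi(0)=\psi_0,
\end{equation}
on $\R^3$, where $\la=\pm1$. The mass $\norm\psi_2^2$ and the energy
\[
\mathcal H[\psi]=\int\tfrac12|\nabla\psi|^2+\tfrac12V|\psi|^2+\tfrac\la4|\psi|^4\,dx
\]
are conserved. Data which are small in $H^1$ give global solutions which remain small.

Let $H_0$ have two eigenvalues $e_0<e_1<0$, with real normalized eigenfunctions $\phi_0>0$ and $\phi_1$. Put $e_{01}=e_1-e_0$. From each eigenvalue there bifurcates a curve of small real solutions of
\begin{equation}\label{bound}
H_0Q+\la Q^3=EQ .
\end{equation}
These are the nonlinear {\it ground states} and {\it excited states}. For the linear equation, a superposition of $\phi_0$ and $\phi_1$ lasts forever. For \eqref{nls}, one expects it to radiate, so that the ground states attract nearby solutions and the excited states are unstable. The reason is that the nonlinearity generates the frequencies $e_0+ne_{01}$, $n\in\mathbb Z$, and some of these lie in the continuous spectrum. Let $N\ge2$ be the least integer with $e_0+Ne_{01}>0$. There are two cases:

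\medskip
\hspace*{1cm}1. Resonant case: $N=2$, that is, $e_0<2e_1$.

\hspace*{1cm}2. Non-resonant case: $N\ge3$.
\medskip

When $H_0$ has a single eigenvalue no such mechanism is needed, and asymptotic stability is known \cite{SW1,GNT}. The mechanism was found by Sigal \cite S and developed in \cite{BP,SW2}. In the resonant case, Tsai and Yau \cite{TY1,TY2,TY4} and Soffer and Weinstein \cite{SW3} described small localized solutions under the {\it Fermi golden rule} assumption
\begin{equation}\label{fgr}
\Im\big(\phi_0\phi_1^2,\,(H_0+e_0-2e_1-i0)^{-1}\phi_0\phi_1^2\big)>0 .
\end{equation}
In \cite{TY3}, Tsai and Yau constructed solutions converging to excited states. They showed that the excited states are linearly unstable in the resonant case if \eqref{fgr} holds, and that the linearized spectrum is purely imaginary in the non-resonant case. For $N\ge3$, asymptotic stability of ground states and instability of excited states were proved by Gang and Sigal \cite{GS}, Cuccagna \cite{C1,C2}, and Cuccagna and Maeda \cite{CM1,CM2}. The papers \cite{CM1,CM2} treat all small $H^1$ data and any number of eigenvalues.

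Each of these results on damping assumes \eqref{fgr} or an analogue of higher order, in which $\phi_0\phi_1^2$ is replaced by a recursively defined function. The assumption is believed to be generic; see the survey \cite{CM3}. It has been checked in special models, for example in \cite{KKS,M}. To our knowledge, it was not known whether the expected behavior can fail for exceptional potentials. We show that it cannot. Our assumptions concern only the linear spectrum.

\medskip
\noindent{\bf Assumption A0}: $V\in C_c^\infty(\R^3)$ is real, and $H_0$ has exactly two negative eigenvalues $e_0<e_1$, counted with multiplicity.

\noindent{\bf Assumption A1}: Zero is neither an eigenvalue nor a resonance of $H_0$.

\noindent{\bf Assumption A2}: $e_0+ne_{01}\ne0$ for all integers $n$.
\medskip

No symmetry is assumed. Write $\mathrm{dist}(\psi,Q)=\inf_\theta\norm{\psi-e^{i\theta}Q}_{H^1}$, and let $h_1(M)$ be the energy of the small excited state of mass $M$.

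\begin{theorem}\label{main}
Assume A0--A2 and let $\la=\pm1$. There is $M_0>0$ with the following property. For every ground or excited state $Q$ with $0<\norm Q_2^2\le M_0$, there is $\delta>0$ such that:

(1) If $Q$ is a ground state and $\mathrm{dist}(\psi_0,Q)\le\delta$, then
\begin{equation}\label{asymp}
\lim_{t\to\infty}\big\Vert\psi(t)-e^{i\theta(t)}Q_+-e^{it\Delta}\eta_+\big\Vert_{H^1}=0
\end{equation}
for a ground state $Q_+$ near $Q$, a real function $\theta(t)$ and some $\eta_+\in H^1$.

(2) If $Q$ is an excited state and $\mathrm{dist}(\psi(t),Q)\le\delta$ for all $t\ge0$, then \eqref{asymp} holds with an excited state $Q_+$, and
\begin{equation}\label{above}
\mathcal H[\psi_0]\ge h_1(\norm{\psi_0}_2^2).
\end{equation}
There are data arbitrarily close to $Q$ which violate \eqref{above}. Hence $Q$ is orbitally unstable, in both the resonant and the non-resonant case.
\end{theorem}

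The golden rule coefficient is the first of infinitely many coefficients which measure the radiation of a two-frequency solution. The main step is Theorem \ref{profile} (3): {\it for no potential satisfying A0 and A2 do all of these coefficients vanish}. This should be compared with the cubic equation on the line, whose two-soliton bound states form a two-frequency family with no radiation at all.

The idea is as follows. The vanishing of all coefficients is an identity between power series, so it does not depend on the sign of $\la$. Take $\la=1$. The identity then extends analytically along the branch of large ground states. We follow this branch until a harmonic with a nonzero tail $e^{-\ka r}/r$ reaches the threshold $\ka=0$, and we continue to complex $\ka$. A product of $B$ such tails and one ground state tail $e^{-m_0r}/r$ resonates with a free wave $e^{-ikr}/r$ when
\[
m_0+B\ka=ik .
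\]
For large $B$ this happens at small $\ka$. At that point a radiation amplitude has a singularity which is determined by the equation at infinity, where $V=0$. The leading contribution cancels, as it must in view of the one-dimensional example. The next one comes from the term $\frac2r\partial_r$ of the Laplacian. It is a nonzero multiple of $B^2(B^2-4)$, so the amplitude is not identically zero.

Several ingredients are borrowed. The approximate solutions of \S2 are a higher order version of the refined profiles of \cite{CM2}, and \S4 follows the scheme of \cite{CM1,CM2}. Analytic dependence of golden rule coefficients on a parameter is used in \cite{KKS,CM4}. Denzler \cite D and Birnir, McKean and Weinstein \cite{BMW} used analytic continuation to exclude families of breathers for perturbed sine-Gordon equations. Our argument is also similar in spirit to the theorem of Aks \cite{Ak} that scattering implies particle production.

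The proof gives no bound on the order at which radiation first appears, and hence no decay rate. It also does not describe small solutions which are far from both families of bound states.

\section{Approximate two-frequency solutions}

Let $(f,g)=\int\bar fg$ and $X_b=e^{-b\jb x}H^2(\R^3)$. Then $X_bX_c\subset X_{b+c}$. We say that $f$ {\it decays at rate} $b$ if $f\in X_c$ for all $c<b$.

Let $G_m$ be convolution with $e^{-m|x|}/4\pi|x|$. If $c\le b$ and $\Re m>\max(c,-b)$, it maps $e^{-b\jb x}L^2$ to $X_c$ and is holomorphic in $m$. For $k,b>0$ the operator $1+VG_{\pm ik}$ is invertible on $X_b$; see \cite A. For $F\in X_b$ and $|\Re m|<b$, define the {\it amplitude}
\[
A_mF(\theta)=\int e^{m\theta\cdot y}F(y)\,dy,\qquad\theta\in S^2 .
\]
It is real analytic in $\theta$. If $F=(-\Delta+m^2)u$ with $u\in X_b$, then $A_mF=0$ and $G_mF=u$.

For $z=(z_0,z_1)\in\C^2$ put $I=(I_0,I_1)=(|z_0|^2,|z_1|^2)$ and
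\[
z^{[n]}=z_1^n\,\bar z_0^{\,n-1}\quad(n\ge1),\qquad z^{[n]}=z_0^{1-n}\,\bar z_1^{\,-n}\quad(n\le0).
\]

\begin{theorem}\label{profile}
Assume A0 and A2, and let $a>0$ be small. For each $K\ge N$ there are functions $u_n(I)\in X_a$ $(|n|\le K)$, $R_n(I)\in X_a$ $(N\le n\le K)$ and $\om_0(I),\om_1(I)$, holomorphic near $0\in\C^2$ and real for real $I$, with the following properties.

(1) $u_j(0)=\phi_j$ and $\om_j(0)=e_j$ for $j=0,1$. With $\om_n=\om_0+n(\om_1-\om_0)$ and $\Phi(z)=\sum_nz^{[n]}u_n(I)$,
\begin{equation}\label{profeq}
H_0\Phi+\la|\Phi|^2\Phi-\sum_n\om_nz^{[n]}u_n=\sum_{n=N}^Kz^{[n]}R_n+T(z),
\end{equation}
where $\norm{T(z)}_{X_a}\le C|z_0z_1|^K$.

(2) For small real $I$,
\begin{equation}\label{coer}
\norm{R_n(I)}_{X_a}^2\le C\Im\big(R_n(I),(H_0-\om_n(0)-i0)^{-1}R_n(I)\big).
\end{equation}

(3) For some $K$, the Taylor series of $\sum_nz^{[n]}R_n$ in $(z,\bar z)$ has a nonzero term of degree less than $K$.
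\end{theorem}

We prove (1) and (2) in this section, and (3) in \S3.

\subsection{A left inverse which preserves decay}

Below, $Y$ runs over an orthonormal basis of real spherical harmonics.

\begin{lemma}\label{left}
Let $0<a<b$.

(1) Near any $\om^0\in\C$ there is a holomorphic family of bounded operators $S(\om):X_b\to e^{-a\jb x}H^4$ such that $S(\om)(-\Delta-\om)u=u$ for $u\in C_c^\infty$.

(2) Let $m\ne0$ and $|\Re m|<b$. If $\Lambda\in X_b^*$ vanishes on $(-\Delta+m^2)C_c^\infty$, then $\Lambda F=\sum_Yc_Y(Y,A_mF)$. The partial sums are bounded by $C\norm\Lambda\norm F$. If $\Lambda$ is holomorphic in $m$, so is $c_Y$.

(3) If $m^2=-\om\ne0$, $|\Re m|<a$, $F\in X_b$ and $A_mF=0$, then $G_mF=S(\om)F$.
\end{lemma}

\pf (1) Fix $a<a'<b_1<b_2<b$. Let $e$ be a unit vector, which we take as the first coordinate direction. For $\xi'\in\R^2$, the polynomial $\xi_1^2+|\xi'|^2-\om^0$ has at most one root in $\Im\xi_1>0$. So one of the two lines $\Im\xi_1=b_j$ keeps a fixed distance from both roots. This gives a measurable partition $\R^2=\mathcal O_1\cup\mathcal O_2$. On the chosen lines $|\xi^2-\om|\ge c(1+|\xi|^2)$ for $\om$ near $\om^0$. As in the classical construction of fundamental solutions, put
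\[
S_eF(x)=(2\pi)^{-3}\sum_{j=1,2}\int_{\mathcal O_j}\int_{\Im\xi_1=b_j}\frac{e^{ix\cdot\xi}\hat F(\xi)}{\xi^2-\om}\,d\xi_1\,d\xi' .
\]
By Cauchy's theorem, $S_e$ is a left inverse on $C_c^\infty$. By Plancherel's theorem, its $j$-th term maps $X_b$ to $e^{-b_jx\cdot e}H^4$. Take a finite smooth partition of unity $\chi_e$, homogeneous of degree zero for large $|x|$, with $b_1x\cdot e\ge a'|x|-C$ on the support of $\chi_e$. Then $S=\sum\chi_eS_e$ has the required properties.

(2) Let $P_Y$ be the projection onto functions of the form $f(|x|)Y(x/|x|)$. These projections commute with $\Delta$ and are orthogonal for the norm $\Vert(1-\Delta)e^{b\jb x}F\Vert_2$. Thus $\Lambda F=\sum\Lambda P_YF$. The distribution $\Lambda P_Y$ solves $(-\Delta+m^2)h=0$, so it is smooth, and it has angular part $Y$. Hence it is a multiple of the nonzero solution $\int e^{m\theta\cdot y}Y(\theta)\,d\theta$.

(3) Apply (2) to $\ell\circ(1-(-\Delta-\om)S)$ for all $\ell\in X_a^*$. We get $F=(-\Delta-\om)SF$. Now apply $G_m$. \epf

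\subsection{Construction of the profile}

Take first $\la=1$, and let $a^2<|e_0+(N-1)e_{01}|$. For real $u_n$ we have
\[
|\Phi|^2\Phi=\sum_{|n|\le3K}z^{[n]}\mathcal N_n(I,u),\qquad
\mathcal N_n=\sum_{n_1-n_2+n_3=n}I_0^{j_0}I_1^{j_1}u_{n_1}u_{n_2}u_{n_3},
\]
where $2j_1=\sum_i|n_i|-|n|$ and $2j_0=\sum_i|n_i-1|-|n-1|$. The terms with $|n|>K$ form $T$.

For $n<N$, $n\ne0,1$, let $\mathbf S_n(\om)=(H_0-\om)^{-1}$. For $n\ge N$ and $\om$ near $e_0+ne_{01}$, take $S$ from Lemma \ref{left} with $b=3a$, and put
\[
S'(\om)=S(\om)(1+VG_{-i\sqrt\om})^{-1},\qquad \mathbf S_n(\om)=\tfrac12\big(S'(\om)+\overline{S'(\bar\om)}\big).
\]
Since $H_0-\om=(1+VG_{-i\sqrt\om})(-\Delta-\om)$ on $C_c^\infty$, the operator $\mathbf S_n$ is a left inverse of $H_0-\om$ there. We solve the system
\begin{equation}\label{system}
\begin{aligned}
&(H_0-\om_j)u_j+\mathcal N_j=0,\quad(\phi_j,u_j)=1&&(j=0,1),\\
&u_n+\mathbf S_n(\om_n)\mathcal N_n=0&&(n\ne0,1,\ |n|\le K).
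\end{aligned}
\end{equation}
At $I=0$ we have $\mathcal N_0=\mathcal N_1=0$, and $\mathcal N_n$ contains only those $u_{n'}$ with $\deg z^{[n']}<\deg z^{[n]}$. So at $I=0$ the system is triangular, and its linearization is invertible because $e_0,e_1$ are simple. The implicit function theorem gives a holomorphic solution. Part (1) follows with
\begin{equation}\label{Rn}
R_n=(H_0-\om_n)u_n+\mathcal N_n=\big(1-(H_0-\om_n)\mathbf S_n(\om_n)\big)\mathcal N_n .
\end{equation}

For $\la=-1$ we use $(-1)^{d_n}u_n(-I)$, $(-1)^{d_n}R_n(-I)$ and $\om_j(-I)$, where $2d_n+1=\deg z^{[n]}$. These satisfy \eqref{profeq}, since $d_{n_1}+d_{n_2}+d_{n_3}+1=d_n+j_0+j_1$. Hence it suffices to prove (2) and (3) for $\la=1$.

We also record the dependence on $K$. Consider the Taylor coefficients of $u_n$, and of $\om_n$ for $n=0,1$, whose power $I_1^j$ satisfies $|n|+2j\le K$. By the formula for $j_1$ they obey a closed subsystem of \eqref{system}, which determines them. This subsystem does not change when $K$ is increased. Therefore
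\begin{equation}\label{consist}
\begin{gathered}
\text{the terms of $\textstyle\sum z^{[n]}R_n$ of degree at most $K$ in $(z_1,\bar z_1)$}\\
\text{are the same for all truncation orders $K'\ge K$.}
\end{gathered}
\end{equation}

\subsection{The defect is controlled by its radiation}

We use the Noetherian property of the ring of holomorphic germs at $0\in\C^2$, and two results of Cartan \cite[Chapter II, D]{GR}. First, an ideal is closed under uniform convergence on a neighborhood of $0$. Second, given generators $g_1,\dots,g_J$ and a neighborhood $\mathcal U$, there is a smaller neighborhood on which $|f|\le C\sup_{\mathcal U}|f|\sum|g_j|$, for all $f$ holomorphic in $\mathcal U$ whose germ lies in the ideal.

Fix $n\ge N$ and let $m=-i\sqrt{\om_n(I)}$. Put
\[
F=(1+VG_m)^{-1}\mathcal N_n\in X_{3a},\qquad g_Y(I)=(Y,A_mF).
\]
Let $\ell\in X_a^*$ with $\norm\ell\le1$. By \eqref{Rn}, $\ell(R_n)=\Lambda F$, where $\Lambda$ is as in Lemma \ref{left} (2). So $\ell(R_n)=\sum c_Yg_Y$, and the series converges locally uniformly in $I$ by Montel's theorem. Thus $\ell(R_n)$ lies in the ideal generated by the $g_Y$. Finitely many $g_Y$ generate it. Taking the supremum over $\ell$, we obtain
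\[
\norm{R_n(I)}_{X_a}^2\le C\sum_Y|g_Y(I)|^2 .
\]
Let $R'=(1+VG_m)^{-1}R_n=F+(-\Delta-\om_n)u_n$. Then $A_mR'=A_mF$. For real $I$,
\[
\Im\big(R_n,(H_0-\om_n(I)-i0)^{-1}R_n\big)=\Im(R',G_mR')=\frac{\sqrt{\om_n}}{16\pi^2}\sum_Y|g_Y|^2 .
\]
Replacing $\om_n(I)$ by $\om_n(0)$ changes the left side by $O(|I|)\norm{R_n}_{X_a}^2$. This proves \eqref{coer}.

\section{Nonvanishing of the radiation}

In this section we prove Theorem \ref{profile} (3). Let $\la=1$ and suppose that it is false. By \eqref{consist}, this means:
\begin{equation}\label{contra}
\text{for every $K$,}\qquad\sum z^{[n]}R_n=O(|z_1|^{K+1}).
\end{equation}
The phrase {\it nearly all} will mean all but countably many. We put
\[
\bM=\begin{bmatrix}2&1\\1&2\end{bmatrix},\qquad\sigma_3=\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
\]

\subsection{The ground state branch and its internal mode}

\begin{lemma}\label{branch}
(1) For each $E\in(e_0,0)$, equation \eqref{bound} has a unique positive solution $Q=Q_E\in H^2$. It is analytic in $E$ with values in $X_b$, for $b<\sqrt{-E}$.

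(2) There is an interval $J_1=(e_0,E^{(1)})$ with $E^{(1)}<0$ such that, for $E\in J_1$, the system
\begin{equation}\label{mode}
(H_0-E+Q^2\bM)w=\nu\sigma_3w
\end{equation}
has a nonzero $H^2$ solution for exactly one $\nu=\nu_0(E)$ in $(0,|E|)$. The solution is unique up to a factor, and $\int w\cdot\sigma_3w>0$ if it is real. Both $\nu_0$ and $w$ are analytic in $E$. At the left and right ends of $J_1$, $\nu_0$ tends to $e_{01}$ and $|E^{(1)}|$ respectively.
\end{lemma}

\pf (1) The functional $\mathcal H-\frac E2\norm\cdot_2^2$ is coercive and takes negative values. A minimizer gives $Q>0$, which decays at rate $\sqrt{-E}$. The maximum principle gives $Q^2\le\norm V_\infty$. The operator $L_-=H_0-E+Q^2$ is nonnegative, with kernel spanned by $Q$. If $\tilde Q$ is another positive solution, then $0\le(\tilde Q,L_-\tilde Q)=\int(Q^2-\tilde Q^2)\tilde Q^2$. Adding the symmetric inequality gives $Q=\tilde Q$. Since $L_+=L_-+2Q^2$ is invertible, $Q_E$ is analytic.

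(2) Write $w=(w_+,w_-)$ and $\xi_\pm=w_+\pm w_-$. Then \eqref{mode} reads $L_\pm\xi_\pm=\nu\xi_\mp$. Let $L$ be the compression of $L_+$ to $Q^\perp$. The system is equivalent to $\xi_+\perp Q$ and $L\xi_+=\nu^2L_-^{-1}\xi_+$. So $\nu^{-2}$ is an eigenvalue of the bounded positive operator $\mathcal B=L^{-1/2}L_-^{-1}L^{-1/2}$ on $Q^\perp$. We have
\[
L-E^2L_-^{-1}\ge L_--E^2L_-^{-1}.
\]
Hence the spectral subspace of $\mathcal B$ for $(E^{-2},\infty)$ has dimension less than the number of negative eigenvalues of $H_0+Q^2$, which is at most two. Thus there is at most one $\nu\in(0,|E|)$. It exists exactly when $\norm{\mathcal B}>E^{-2}$, and it is then simple and analytic. Also $\int w\cdot\sigma_3w=(\xi_+,L_+\xi_+)/\nu>0$.

For $E$ near $e_0$ these objects are given by Theorem \ref{profile} (1). Indeed $E=\om_0(I_0,0)=e_0+I_0\int\phi_0^4+\cdots$ and $Q=\sqrt{I_0}\,u_0(I_0,0)$. This function is positive because it is the lowest eigenfunction of $H_0+Q^2$. The terms linear in $z_1,\bar z_1$ give $w=(u_1,I_0u_{-1})$ and $\nu_0=\om_1-\om_0$. So, as $E\downarrow e_0$,
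\begin{equation}\label{start}
\nu_0\to e_{01},\qquad w\to(\phi_1,0),\qquad Q\to0\ \text{ in $X_b$ for }b<\sqrt{|e_0|}.
\end{equation}
The last limit follows from $Q=-G_{\sqrt{-E}}(VQ+Q^3)$ and $\norm Q_\infty\to0$.

Since $\norm{\mathcal B}$ is continuous in $E$, it remains to show that $H_0+Q^2$ has only one negative eigenvalue for $E$ near $0$. Suppose it has two along a sequence $E_j\uparrow0$. Let $\mathcal O$ be a ball containing the support of $V$. There are real $f_j$ with
\[
(f_j,(H_0+Q_{E_j}^2)f_j)<0,\qquad\int_{\mathcal O}f_j=0,\qquad\int_{\mathcal O}f_j^2=1 .
\]
Along a subsequence, $f_j\to f$ weakly in $\dot H^1$ and strongly in $L^2_{\rm loc}$, and $Q_{E_j}^2\to V_1\ge0$ weak-$*$ in $L^\infty$. The form $\mathfrak q(f)=\int|\nabla f|^2+(V+V_1)f^2$ satisfies $\mathfrak q(f)\le0$. Since $L_-\ge0$, the form is nonnegative on $C_c^\infty$, and by truncation on $\dot H^1$. So it vanishes on the positive part $f^+$, and $(H_0+V_1)f^+=0$. But $f$ changes sign in $\mathcal O$. This contradicts the strong maximum principle. \epf

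For $E\in J_1$ and $n\in\mathbb Z$, define $m_n$ by
\[
m_n^2=-E-n\nu_0(E),\qquad m_n\in[0,\infty)\cup i[0,\infty).
\]
We call this the physical root. The $n$-th harmonic is {\it closed} if $m_n^2>0$ and {\it open} if $m_n^2<0$. By A2, $m_n\ne0$ near $e_0$. For $2\le n\le N-1$, let $J_n=(e_0,E^{(n)})$ be the largest such subinterval of $J_1$ on which $n$ is closed. Then $E^{(n)}\in J_{n-1}$. Put $J_0=J_1$.

\subsection{Formal families}

Let $\chi=V\phi_1$. This function has compact support, and $\int\chi\phi_1<0$.

\begin{definition}
A family of order $K\ge1$ at $E\in J_1$ consists of polynomials
\[
u_n=\sum_{q=|n|}^K\mu^qu_{n,q},\qquad\nu=\sum_{q=0}^{K-1}\mu^q\nu_q,
\]
with $u_{n,q}\in H^2$, $u_{0,0}=Q_E$ and $\nu_0=\nu_0(E)$, such that $\int\chi u_1=\mu$ and
\[
(H_0-E-n\nu)u_n+\sum_{n_1-n_2+n_3=n}u_{n_1}u_{n_2}u_{n_3}=O(\mu^{K+1})\qquad(n\in\mathbb Z).
\]
For $E\in J_n$, the family is $n$-localized if all its coefficients decay at rate $m_n(E)$.
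\end{definition}

From now on in this section, $u_n$ has this meaning. For $n\ge1$ let $U_{n,q}=(u_{n,q},u_{-n,q})$ and $W=V+Q^2\bM$. The equations of order $q\ge1$ are
\begin{equation}\label{block}
\big(-\Delta+\mathrm{diag}(m_n^2,m_{-n}^2)+W\big)U_{n,q}=F_{n,q}.
\end{equation}
Here $F_{n,q}$ is $n\sum_{j=1}^{q-1}\nu_j\sigma_3U_{n,q-j}$ minus the cubic terms whose three factors have order less than $q$. For $n=0$ the equation is scalar, with $W=V+3Q^2$. For $n=1$ we add to $W$ the rank one operator $U\mapsto(\chi,0)\int(\chi,0)\cdot U$, and we set $F_{1,1}=(\chi,0)$. Because $\int\chi u_1=\mu$, equation \eqref{block} remains true.

Let $G=\mathrm{diag}(G_{m_n},G_{m_{-n}})$. The operator $WG$ is Hilbert--Schmidt on $e^{-b\jb x}L^2$ for $0<b<m_0$. Let $D_n=\det_2(1+WG)$, which does not depend on $b$. If $D_n\ne0$, an exponentially decaying solution of \eqref{block} is given by
\begin{equation}\label{rec}
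U_{n,q}=G(F_{n,q}-WU_{n,q}),\qquad WU_{n,q}=(1+WG)^{-1}WGF_{n,q}.
\end{equation}
We write this as $U_{n,q}=\mathcal G_nF_{n,q}$. In particular $w=U_{1,1}=\mathcal G_1(\chi,0)$ is the normalized internal mode. For $q\ge2$ write $F_{1,q}=\nu_{q-1}\sigma_3w+F'_{1,q}$. Since $\mathcal G_1$ is symmetric, the condition $\int\chi u_{1,q}=0$ becomes
\begin{equation}\label{recnu}
\nu_{q-1}=-\Theta^{-1}\int(\chi,0)\cdot\mathcal G_1F'_{1,q},\qquad\Theta=\int w\cdot\sigma_3w>0 .
\end{equation}
We refer to \eqref{rec}--\eqref{recnu} as {\it the recursion}.

\begin{lemma}\label{det}
For nearly all $E\in J_1$, no $m_n$ and no $D_n$ vanishes.
\end{lemma}

\pf The zeros of $m_n^2$ are isolated. We have $D_0\ne0$ since $L_+>0$. Next, $D_1\ne0$ exactly when the solution of \eqref{mode} has $\int\chi w_+\ne0$. This holds near $e_0$ by \eqref{start}, and so for nearly all $E$.

Let $n\ge2$. Where $n$ is closed, $D_n\ne0$ because $n\nu_0$ is not an eigenvalue of \eqref{mode}. On the maximal intervals where $n$ is open, $D_n$ is analytic. We show from left to right that it is not identically zero on any of them. If the interval starts at $e_0$, this follows from \eqref{start} and the invertibility of $1+VG_{m_{\pm n}}$ in the limit. Otherwise it starts at a zero $E_c$ of $m_n^2$. Near $E_c$ we have $D_n=d(E,m_n)$, where $d$ is holomorphic near $(E_c,0)$ and real for real arguments. If $m_n^2$ changes sign at $E_c$, the curve $m^2=m_n^2(E)$ is irreducible, and $d\ne0$ on its closed side. If not, $n$ is also open on the left. There the two values $d(E,\pm m_n)$ are complex conjugate, so $d\not\equiv0$ on both branches of the curve. \epf

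We discard from now on the exceptional values of $E$ in Lemma \ref{det} whenever we speak of a family at a real $E$.

\subsection{Continuation to a threshold}

\begin{lemma}\label{cont}
Fix $0\le n\le N-1$ and $K\ge1$.

(1) Let $E\in J_n$. A family at $E$ whose coefficients lie in $X_b$ for some $b>\Re m_{n+1}$ is $n$-localized.

(2) An $n$-localized family of order $K$ exists either for nearly all $E\in J_n$ or for at most countably many. In the first case let $E_c\in J_n$ be arbitrary and $b<m_n(E_c)$. With $E=E_c-t^2$, the coefficients are meromorphic near $t=0$ with values in $X_b$.
\end{lemma}

\pf (1) We use induction on the order $q$. The potential $W$ decays at rate $2m_0$, so $F-WU$ decays at rate $m_n$. For $j\le n$ we have $m_j\ge m_n$, and $G_{m_j}$ preserves this rate. For $j>n$ we have $\Re m_j<b$, so the source $(-\Delta+m_j^2)u_{j,q}$ has zero amplitude. Lemma \ref{left} (3) then shows that $u_{j,q}$ decays at rate $m_n$.

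(2) We may take $\Re m_{n+1}(E_c)<b<m_n(E_c)$. On a small disc in $t$, choose holomorphic roots $m_j$, $|j|\le K$, which are physical for $t>0$. Then $\Re m_j>b$ for $j\le n$, and $|\Re m_j|<b$ for $j>n$. The functions $D_j$ and $\Theta$ are not identically zero.

Suppose that an $n$-localized family exists for uncountably many $t$ in the disc with $E$ real. At nearly all of these points it is given by the recursion. Assume that the coefficients of order less than $q$ extend meromorphically to the disc and decay at rate $b$. By the recursion, the same holds for the sources $F-WU$ of order $q$, and hence for $u_{j,q}$ with $j\le n$. For $j>n$, the amplitude of the source is meromorphic in $t$ and has uncountably many zeros. So it vanishes identically. By Lemma \ref{left} (3), $u_{j,q}$ is meromorphic and decays at rate $b$.

By induction and (1), an $n$-localized family exists for nearly all real $E$ near $E_c$. Thus the alternative in (2) holds locally, and $J_n$ is connected. \epf

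We now use \eqref{contra}. Take $z$ real in the profile of Theorem \ref{profile}. Solve $\om_0(I)=E$ for $I_0$, and change the variable $z_1$ to $\mu$ so that the normalization holds. For every $E$ close to $e_0$, this gives a family of order $K$ with coefficients in $X_a$. It is $(N-1)$-localized, since $\Re m_N=0$. So there is a least $n_*\in\{1,\dots,N-1\}$ such that
\begin{equation}\label{nstar}
\text{$n_*$-localized families of all orders exist for nearly all $E\in J_{n_*}$.}
\end{equation}

Let $q_*$ be the least order for which $(n_*-1)$-localized families exist for at most countably many $E$. If $n_*\ge2$, it is finite by minimality of $n_*$. If $n_*=1$, then $q_*=1$. Otherwise $A_{m_1}(Vw_++Q^2(2w_++w_-))=0$ for nearly all $E$, and \eqref{start} gives $A_{\sqrt{|e_1|}}(V\phi_1)=0$. Expansion in spherical harmonics then shows that $\phi_1$ has compact support, contrary to unique continuation.

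Put $\ka=m_{n_*}$ and $E_*=E^{(n_*)}<0$. Then $\ka\to0$ as $E\uparrow E_*$. The source $(-\Delta+\ka^2)u_{n_*,q_*}$ decays at rate $m_{n_*-1}$. Let $A(\theta)$ be its amplitude $A_\ka$. For nearly all $E\in J_{n_*}$,
\begin{equation}\label{Anz}
A\not\equiv0\quad\text{on }S^2 .
\end{equation}
Indeed, if $A\equiv0$, the proof of Lemma \ref{cont} (1) shows that the family of order $q_*$ is $(n_*-1)$-localized.

There is a local parameter $t$, with $E=E_*-t^d$ and $t>0$ corresponding to $J_{n_*}$, such that $\ka$ is holomorphic and $A,\Theta$ are meromorphic near $t=0$. For $n_*\ge2$ this follows from Lemma \ref{cont} (2), with $d=2$, because $E_*\in J_{n_*-1}$. For $n_*=1$, consider the determinant of the first block without the rank one term, with $m_1=\ka$ and $m_{-1}=(-2E-\ka^2)^{1/2}$. It is holomorphic in $(E,\ka)$ near $(E_*,0)$. It vanishes on the arc $(E,\ka(E))$, and by Lemma \ref{branch} it does not vanish identically. Puiseux's theorem provides $t$. By \eqref{rec}, the source of $w$ is meromorphic in $t$ and decays exponentially, so $A$ is meromorphic. So is $\Theta$, since $G_\ka^2$ has the kernel $e^{-\ka|x-y|}/8\pi\ka$.

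We have $n_*\nu_0=m_0^2-\ka^2$. So the other roots are holomorphic on a fixed disc in $t$, and uniformly in $l\ge1$,
\begin{equation}\label{roots}
m_{n_*-l}=m_0\sqrt{l/n_*}\,(1+O(\ka^2)),\qquad m_{n_*+l}=im_0\sqrt{l/n_*}\,(1+O(\ka^2)).
\end{equation}
In particular $m_{2n_*}=ik$, where $k=(m_0^2-2\ka^2)^{1/2}$.

\subsection{Complex scaling}

We use the complex distortion of Hunziker \cite H. Let $h$ be smooth and nondecreasing, with $h=0$ on $[0,1]$, $h=1$ near infinity, and $\sup rh'(r)$ small. Put
\[
\gamma_s(x)=x+s\,h(|x|/R)\,x,\qquad\zeta=1+s .
\]
Here $s$ lies in a small neighborhood of the segment $\Sigma=[0,e^{-i\pi/4}-1]$, and $V$ is supported in $|x|<R$. We have $\gamma_s(x)-\gamma_s(y)=(1+sM)(x-y)$, where $M$ is a real symmetric matrix with spectrum in $[0,1+\sup rh']$. Hence $(\gamma_s(x)-\gamma_s(y))^2/|x-y|^2$ is a convex combination of numbers close to $(1+\Sigma)^2$. It therefore has a square root with positive real part. The resulting complex distance $d_s(x,y)$ satisfies
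\[
c|x-y|\le\Re d_s\le|d_s|\le C|x-y|,\qquad d_s=\zeta|x-y|+O_R(1),
\]
with $c,C$ independent of $R$. Define
\[
G^s_mf(x)=\int\frac{e^{-md_s(x,y)}}{4\pi d_s(x,y)}f(y)\,d\gamma_s(y),\qquad d\gamma_s(y)=\det D\gamma_s(y)\,dy .
\]
Its kernel is $O(e^{-\Re(\zeta m)|x-y|}/|x-y|)$. For small real $s$, it is $G_m$ after the change of variables $\gamma_s$. In the rest of this section, rates of decay are measured in the supremum norm, still with an arbitrarily small loss. Then $G_m^s$ preserves any positive rate not exceeding $\Re(\zeta m)$.

We first continue $Q\circ\gamma_s$. On $|x|\ge R$, consider
\[
Q^s=-G^s_{m_0}\big[1_{|y|<R}(VQ+Q^3)\big]-G^s_{m_0}\big[1_{|y|\ge R}(Q^s)^3\big].
\]
For complex $E$ near $E_*$, the first term is at most $Ce^{-c'|x|}$, with $C,c'$ independent of $R$. So for $R$ large, which we now fix, the equation has a unique small solution by contraction. It decays exponentially and is holomorphic in $(E,s)$. Put $Q^s=Q$ on $|x|<R$. For real $s$ we have $Q^s=Q\circ\gamma_s$. By analytic continuation,
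\begin{equation}\label{Qs}
Q^s=-G^s_{m_0}(VQ^s+(Q^s)^3)\quad\text{on }\R^3 .
\end{equation}
Iteration shows that $Q^s$ decays at rate $\Re(\zeta m_0)$.

The {\it scaled recursion} is \eqref{rec}--\eqref{recnu} with $G^s,Q^s$ in place of $G,Q$, and with the same function $\Theta(t)$. Its determinants are holomorphic in $s$ and are unchanged by a real change of variables. So they equal $D_n(t)$. We keep the notation $u_{n,q}$ for the scaled coefficients.

We shall take
\begin{equation}\label{zeta}
\zeta=1+s(t)=\frac{c_*}{k+im_0},\qquad c_*=\sqrt{2|E_*|},\qquad p=\zeta\ka .
\end{equation}
Then $\zeta=e^{-i\pi/4}$ at $t=0$, and
\begin{equation}\label{gap}
i\zeta k=\zeta m_0+ic_* .
\end{equation}
For small $t>0$, $\arg p$ is close to $-\pi/4$. Starting from these points, $t$ continues as a holomorphic function of $p$ in a small disc slit along the negative axis. Let $\mathcal D=\{|p|<p_0,\ \Re p>0\}$ with $p_0$ small, and put $\rho=\Re(i\zeta k)$.

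\begin{lemma}\label{scaled}
One can choose $p_0$ so that the following holds for every $K\ge q_*$. Let $p\in\mathcal D$ not be a zero of $D_0,\dots,D_K$ or $\Theta$. Then the scaled recursion with $s=s(t)$ is defined up to order $K$, and:

(1) Each $u_{2n_*,q}$ decays at some rate strictly greater than $\rho$.

(2) For $q<q_*$, $u_{n_*,q}$ decays at some rate strictly greater than $\Re p$. Moreover, the source $f$ in $u_{n_*,q_*}=G^s_\ka f$ satisfies $\int e^{\ka\theta\cdot\gamma_s(y)}f(y)\,d\gamma_s(y)=A(\theta)$.
\end{lemma}

\pf We use the two constants theorem in the following form. Let $\mathcal U$ be a domain in $\C$ or $\C^2$ and $\mathcal K\subset\mathcal U$ compact. Let $\mathcal V\subset\mathcal U$ be a nonempty open set or, in one variable, a real interval. There is $\vartheta\in(0,1)$ such that
\begin{equation}\label{tc}
\sup_{\mathcal K}|f|\le(\sup_{\mathcal V}|f|)^\vartheta(\sup_{\mathcal U}|f|)^{1-\vartheta}
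\end{equation}
for all holomorphic $f$. We apply this for each fixed $x$. It shows that a holomorphic family which decays exponentially on $\mathcal V$, and grows at a sufficiently small exponential rate on $\mathcal U$, decays exponentially on $\mathcal K$.

{\it Step 1: small $s$.} Fix a small $t_1>0$ which is not exceptional. We claim that the scaled coefficients are holomorphic near $(t_1,0)$ and decay at a positive rate. Assume this for the orders below $q$. By \eqref{rec}, a coefficient of order $q$ is holomorphic and $O(e^{C\delta|x|})$ for $|s|,|t-t_1|<\delta$. For real $s$ it is the unscaled coefficient composed with $\gamma_s$, which decays at a fixed rate by \eqref{nstar} and Lemma \ref{cont}. Apply \eqref{tc} to the disc $|s|<\delta$, its real diameter, and the disc $|s|\le\delta/2$. The exponent $\vartheta$ does not depend on $\delta$, so the claim follows for small $\delta$.

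{\it Step 2: rates.} Let $\mathcal P$ consist of the points $(t_1,s)$ with $s\in(0,s(t_1)]$, and of the points $(t,s(t))$ with $p$ as in the lemma. This set is connected. On it, $\Re(\zeta\ka)>0$ and $\Re(\zeta m_0)\ge\rho>0$. For a small $\e>0$ depending only on $n_*$, put
\begin{gather*}
r_0=\min(\Re(\zeta\ka),\e\rho),\qquad r_{n_*}=\rho,\qquad r_{-n_*}=\rho-r_0,\\
r_l=(1-\e)\rho\,\min(|l|/n_*,2)^{1/2}\qquad(l\ne0,\pm n_*).
\end{gather*}
By \eqref{roots}, if $p_0$ is small independently of $K$, then $\Re(\zeta m_n)\ge r_{n-n_*}$ for $|n|\le K$ on a neighborhood of $\mathcal P$. We also have
\begin{equation}\label{sub}
r_{l_1}+r_{l_2}+r_{l_3}\ge r_l\qquad\text{if }l=l_1-l_2+l_3 .
\end{equation}
This is immediate if at most one $l_j$ is nonzero. If at least two are nonzero, squaring the sum shows that
\begin{equation}\label{strict}
r_{l_1}+r_{l_2}+r_{l_3}\ge(1-\e)\rho\,\big(\min(|l|/n_*,2)+2/n_*\big)^{1/2}\ge r_l+\e\rho .
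\end{equation}
The term $WU$ decays at rate $2\Re(\zeta m_0)$, which exceeds every $r_l$. By induction, the recursion is defined and holomorphic near $\mathcal P$, and $u_{n,q}$ decays at rate $r_{n-n_*}$, locally uniformly.

{\it Step 3: proof of (1).} The family $e^{i\zeta k|x|}u_{2n_*,q}(x)$ is holomorphic near $\mathcal P$. By Step 2 it is $O(e^{\delta|x|})$ for every $\delta>0$, locally uniformly. By Step 1 it decays exponentially near $(t_1,s)$ for small $s$, where $\rho$ is small. Now apply \eqref{tc}.

{\it Step 4: proof of (2).} We claim that the coefficients of order $q<q_*$, multiplied by a power of $t$, are holomorphic and decay at a fixed positive rate for $t$ near $0$ and $s$ near $\Sigma$. If $q_*=1$ only $Q^s$ is involved. Otherwise $n_*\ge2$, and we use induction on $q$. Near $s=0$, the argument of Step 1 applies with $t_1=0$, by Lemma \ref{cont} (2) at $E_*\in J_{n_*-1}$. Near the rest of $\Sigma$ we have $\Re(\zeta m_n)>0$ for $n\ne n_*$. There the new coefficient grows at most at rate $|\zeta\ka|$, which tends to zero with $t$. So \eqref{tc} in the variable $s$ proves the claim.

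It follows that the source $f$ of order $q_*$ decays at a fixed rate. The integral in (2) is then holomorphic in $s$, and it equals $A$ for real $s$. We decrease $p_0$ once more, depending only on $q_*$. \epf

\subsection{Expansions at infinity}

The integral
\[
A^0(\theta)=-\int e^{m_0\theta\cdot\gamma_s(y)}(VQ^s+(Q^s)^3)\,d\gamma_s(y)
\]
is also independent of $s$. At $E=E_*$ its mean is nonzero. To see this, let $y(r)$ be $r$ times the spherical mean of $Q$. It is positive and solves $y''=(m_0^2+O(e^{-m_0r}))y$. Since it decays, it is asymptotic to a nonzero multiple of $e^{-m_0r}$.

Both $A$ and $A^0$ are real analytic in $\theta$. By \eqref{Anz}, we may therefore assume that for $0<|p|<p_0$ the function $A$ has no pole and $AA^0\not\equiv0$ on $S^2$. Fix an even integer $B\ge4$ with $c_*/B<p_0$. From now on we use \eqref{zeta} with
\[
p=ic_*/B+\tau,\qquad0<\tau\le\tau_0 .
\]
We take $\tau_0$ so small that Lemma \ref{scaled} applies with $K=Bq_*$, and $r_0=\tau$. By \eqref{gap}, $\Re(\zeta m_0)=\rho$ and
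\begin{equation}\label{res}
\zeta m_0+Bp=i\zeta k+B\tau .
\end{equation}
The parameters $\zeta$ and $m_n$ are holomorphic at $\tau=0$. The factors $(1+WG)^{-1}$ and $\Theta^{-1}$ have at most poles there.

\begin{definition}
A family $f(\tau,x)$ is regular at a given rate if, for some $M$, all $\tau$-derivatives of $\tau^Mf$ decay at that rate, uniformly in $\tau$. It has an expansion at rate $\varrho(\tau)\ge0$, written
\[
f\sim\sum_\sigma e^{-\sigma r}\sum_{j\ge j_0}r^{-j}f_{\sigma,j}(\tau,\theta,\log r),\qquad x=r\theta,
\]
if the following hold for some $M$. There are finitely many exponents $\sigma(\tau)$, smooth on $[0,\tau_0]$, with $\Re\sigma\ge\varrho$. Each $\tau^Mf_{\sigma,j}$ is a polynomial in $\log r$ with coefficients smooth on $[0,\tau_0]\times S^2$. For every $L$, if $\tilde f$ is a sufficiently long partial sum cut off to large $r$, then the $\tau$-derivatives of $\tau^M(f-\tilde f)$ of order at most $L$ are $O(e^{-\varrho r}\jb r^{-L})$.
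\end{definition}

Expansions can be multiplied, and their rates add.

\begin{lemma}\label{solve}
Let $m\in\{\ka,m_0,ik\}$, $\hat m=\zeta m$ and $\varrho=\Re\hat m$. Let $f$ have an expansion at rate $\varrho$. Suppose each exponent $\sigma$ either equals $\hat m$, or satisfies $\sigma(0)\ne\pm\hat m(0)$ and $\Re\sigma>\varrho$ for $\tau>0$. Then $G_m^sf$ has an expansion at rate $\varrho$, with the same exponents together with $\hat m$. This expansion solves $(-\zeta^{-2}\Delta+m^2)u=f$ formally. If $f\sim0$, it contains no logarithms and begins with
\[
\frac{e^{-\hat mr}}{4\pi\zeta r}\int e^{m\theta\cdot\gamma_s(y)}f(y)\,d\gamma_s(y).
\]
\end{lemma}

\pf We have
\[
(-\Delta+\hat m^2)\frac{e^{-\sigma r}v}r=\frac{e^{-\sigma r}}r\big((\hat m^2-\sigma^2)v+2\sigma v_r-v_{rr}-r^{-2}\Delta_{S^2}v\big).
\]
So a formal solution can be found term by term. We divide by $\hat m^2-\sigma^2$ if $\sigma\ne\hat m$. If $\sigma=\hat m$ we integrate in $r$, using $\hat m(0)\ne0$.

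Let $u'$ be a long partial sum of it, cut off to the region where $\gamma_s(x)=\zeta x$. For $\tau>0$ we have $G^s_m(-\zeta^{-2}\Delta+m^2)u'=u'$. Indeed, for compactly supported functions this follows from the case of real $s$, and we can pass to the limit since $\varrho>0$. Thus $G^s_mf=u'+G_m^sf'$. Here $\tau^Mf'$ and its first $L'$ derivatives are $O(e^{-\varrho r}\jb r^{-L'})$, with $L'$ as large as we wish.

For $r$ large and $|y|\le r^{1/4}$, Taylor's formula gives
\[
\frac{e^{-md_s(x,y)}}{d_s(x,y)}=\frac{e^{-\hat mr}e^{m\theta\cdot\gamma_s(y)}}{\zeta r}\Big(1+\sum_{0<j<L}r^{-j}P_j(\theta,\gamma_s(y))+O(\jb y^{2L}r^{-L})\Big),
\]
with polynomials $P_j$. The region $|y|>r^{1/4}$ contributes $O(e^{-\varrho r}r^{-L})$, both for the kernel and for its Taylor terms, if $L'$ is large. This uses $|x-y|+|y|\ge r$. Each $\tau$-derivative costs only a power of $\jb x\jb y$. We obtain the expansion to any finite accuracy. It solves the formal equation, because the Taylor series of the kernel solves the homogeneous one.

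Finally, the coefficients of $e^{-\hat mr}$ do not depend on the length of $u'$. For $\tau>0$ they form the asymptotic series of $e^{\hat mr}G^s_mf$. So after multiplication by $\tau^M$ they are smooth. \epf

\begin{lemma}\label{struct}
Let $q<Bq_*$. Each $u_{n,q}$ is regular at rate $r_{n-n_*}$. Moreover:

(1) $u_{n_*,q}$ has an expansion at rate $\tau$ with exponents $bp$, $b\ge1$ odd.

(2) $u_{0,q}$ has an expansion at rate $\rho$ with exponents $\zeta m_0+bp$, $b\ge0$ even.

(3) $u_{2n_*,q}$ has an expansion at rate $\rho$ with exponents $\zeta m_0+bp$, $b\ge2$ even.

\noindent In each case only those $b$ with $bq_*\le q$ occur.
\end{lemma}

\pf For $q=0$, apply Lemma \ref{solve} to \eqref{Qs}. Assume the lemma for lower orders. The sources $F$ are regular at the stated rates by \eqref{sub}. Consider the harmonics $n=n_*,0,2n_*$. By \eqref{strict}, a cubic term with two or more factors outside the harmonic $n_*$ has zero expansion. The remaining cubic terms come from
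\begin{equation}\label{three}
u_{n_*}^3,\qquad u_{n_*}^2(2u_0+u_{2n_*}),\qquad u_{n_*}^2(u_0+2u_{2n_*}),
\end{equation}
respectively. These, and the terms containing $\nu_j$, have expansions of the stated form. The hypothesis of Lemma \ref{solve} holds for them. In case (3) this is because $b<B$; see \eqref{res}.

Apply Lemma \ref{solve} to these three harmonics, and the kernel bound to the others. We find that $GF$ and its $\tau$-derivatives grow at most polynomially, after multiplication by a power of $\tau$. By \eqref{rec}, $WU$ is then regular at rate $2\rho$, so its expansion is zero. Applied first to $F'_{1,q}$, this shows that $\nu_{q-1}$ is smooth up to a power of $\tau$. Applied to the full sources, it gives the assertions for $U=G(F-WU)$, except for two possible exponents. These are $i\zeta k$ in (3), and $p$ in (1) when $q<q_*$. For $\tau>0$ either one would dominate all the other terms. Lemma \ref{scaled} shows that their coefficients vanish. \epf

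Let $\sP$ and $\sQ$ be the expansions of $u_{n_*,q_*}$ and $Q^s$. Their sources have zero expansion. So by Lemmas \ref{scaled} (2) and \ref{solve},
\[
\sP=\frac{e^{-pr}}{4\pi\zeta r}\big(A(\theta)+O(r^{-1})\big),\qquad\sQ=\frac{e^{-\zeta m_0r}}{4\pi\zeta r}\big(A^0(\theta)+O(r^{-1})\big).
\]
These series are determined by their first terms. They have no logarithms, and no poles at $\tau=0$.

Call $b$ the {\it degree} of a term in Lemma \ref{struct}, and call the term {\it extremal} if $bq_*=q$. Let $\Psi,f,g$ be the sums of the extremal terms in (1), (2), (3). A product is extremal only if all its factors are, and the terms containing $\nu_j$, $j\ge1$, are never extremal. By \eqref{three}, in the variable $\zeta x$ and in degrees less than $B$,
\begin{equation}\label{far}
\begin{aligned}
(-\Delta+\ka^2)\Psi&=-\Psi^3,&\qquad\Psi&=\sP+\cdots,\\
(-\Delta+m_0^2)f&=-\Psi^2(2f+g),&f&=\sQ+\cdots,\\
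(-\Delta-k^2)g&=-\Psi^2(f+2g).
\end{aligned}
\end{equation}
The terms of higher degree are determined uniquely, by division by nonzero numbers. So they too have no logarithms and no poles.

\subsection{Proof of Theorem \ref{profile} (3)}

Let $u=u_{2n_*,Bq_*}$ and $\hat m=i\zeta k$. As in the proof of Lemma \ref{struct}, $u$ is regular at rate $\rho$. For large $r$, $(-\Delta+\hat m^2)u$ has an expansion at rate $\rho$ with exponents $\zeta m_0+bp$, $2\le b\le B$. Its part of degree $B$ is that of $-\zeta^2\Psi^2(f+2g)$.

We subtract from $u$ a long partial sum, cut off to large $r$, of the series $g_B\sP^B\sQ$ given by Lemma \ref{oned} in the appendix. The new function $\tilde u$ is regular. For each $\tau>0$ it decays at a rate greater than $\rho$, by Lemma \ref{scaled} (1) and \eqref{res}. By Lemma \ref{oned}, the part of degree $B$ of $\tilde F=(-\Delta+\hat m^2)\tilde u$ is
\[
e^{-(\hat m+B\tau)r}\sum_{j\ge B+2}r^{-j}f_j(\tau,\theta).
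\]
The $f_j$ are smooth, and $f_{B+2}(0,\cdot)$ is a nonzero multiple of $A^BA^0$. Choose a spherical harmonic $Y$, of degree $\ell$, with $\int f_{B+2}(0,\theta)Y\,d\theta\ne0$.

The function $y(r)=r\int\tilde u\,Yd\theta$ solves
\[
-y''+\big(\hat m^2+\ell(\ell+1)r^{-2}\big)y=r\int\tilde FY\,d\theta
\]
for large $r$. The homogeneous equation has a solution $y_+=e^{\hat mr}P(1/r)$, where $P$ is a polynomial with $P(0)=1$. Let $\chi_\infty$ be a smooth cutoff to large $r$. We multiply by $\chi_\infty y_+$ and integrate by parts. For $\tau>0$ there is no boundary term at infinity, because $\tilde u$ and $\tilde F$ decay faster than $e^{-\rho r}$ times any power of $r$. Hence
\begin{equation}\label{final}
\iint\chi_\infty y_+\,r\tilde FY\,d\theta\,dr=-\int(\chi_\infty''y_++2\chi_\infty'y_+')\,y\,dr .
\end{equation}
For a fixed large $M$, $\tau^M$ times the right side is smooth on $[0,\tau_0]$.

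We insert the expansion of $\tilde F$ in the left side and multiply by $\tau^M$. The remainder contributes a function with as many bounded derivatives as we wish. The integral
\[
\int\chi_\infty e^{-\sigma r}r^{-j}(\log r)^{j'}dr
\]
is smooth in $\sigma$ on $\{\Re\sigma\ge0,\ \sigma\ne0\}$, by integration by parts. So the terms with $b<B$ are smooth. For $j\ge1$ and $j'=0$, the integral is $(-1)^j\sigma^{j-1}\log\sigma/(j-1)!$ plus an entire function. The terms with $b=B$ have $\sigma=B\tau$ and $j\ge B+1$, and the one with $j=B+1$ has a nonzero coefficient at $\tau=0$.

Thus \eqref{final} shows that $\tau^{M+B}c(\tau)\log\tau$ has a bounded derivative of order $M+B$, for some smooth $c$ with $c(0)\ne0$. This is false. So \eqref{contra} is impossible, and Theorem \ref{profile} is proved. \epf

\section{Solutions near ground states and excited states}

We now prove Theorem \ref{main}. Fix $K$ as in Theorem \ref{profile} (3). Let $\Pc$ be the projection onto the continuous spectrum of $H_0$. For $N\le n\le K$ put
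\[
Z_n=z^{[n]}R_n(I),\qquad\mathfrak r(z)=\sum_n\norm{Z_n}_{X_a},\qquad\mathbf R_n=(H_0-\om_n(0)-i0)^{-1}\Pc .
\]
Under A0--A1 we have two standard estimates. The first is the endpoint Strichartz estimate \cite{KT,Y}. If $\eta=\Pc\eta$ and $i\partial_t\eta=H_0\eta+\Pc F$, then
\begin{equation}\label{str}
\norm\eta_{L^\infty H^1\cap L^2W^{1,6}}\le C\norm{\eta(0)}_{H^1}+C\norm F_{L^2W^{1,6/5}} .
\end{equation}
The second is the singular local decay estimate \cite{SW2,TY1}. For $\sigma$ large and $t\ge0$,
\begin{equation}\label{sing}
\norm{\jb x^{-\sigma}e^{-itH_0}\mathbf R_nf}_2\le C\jb t^{-3/2}\norm{\jb x^\sigma f}_2 .
\end{equation}

Since $\Phi(z)=z_0\phi_0+z_1\phi_1+O(|z|^3)$, a small solution can be written uniquely as
\[
\psi(t)=\Phi(z(t))+\eta(t),\qquad\eta=\Pc\eta .
\]
On the axes $z_1=0$ and $z_0=0$, the right side of \eqref{profeq} vanishes. There $\Phi$ gives the ground states and the excited states, with their phases.

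\begin{proposition}\label{dyn}
There is $\e>0$ with the following property. Suppose that $\norm{\psi(t)}_{H^1}\le\e$ and $\norm{T(z(t))}_{X_a}\le\e^2\mathfrak r(z(t))$ for all $t\ge0$. Then $\mathfrak r(z(t))\to0$, and $\eta(t)-e^{it\Delta}\eta_+\to0$ in $H^1$ for some $\eta_+$.
\end{proposition}

\pf Let $v_j=\dot z_j+i\om_j(I)z_j$ for $j=0,1$. By \eqref{profeq},
\[
i\partial_t\eta+iD\Phi(z)v=H_0\eta+\sum Z_n+T+\la(|\psi|^2\psi-|\Phi|^2\Phi).
\]
By H\"older's inequality, the last term is at most $C\e^2\norm\eta_{W^{1,6}}$ in $W^{1,6/5}$. Projecting on $\phi_0,\phi_1$, we get $|v|\le C(\norm\eta_{W^{1,6}}+\mathfrak r)$. Both $\Pc D\Phi$ and $DZ_n$ are $O(\e^2)$. Therefore
\begin{gather*}
i\partial_t\eta=H_0\eta+\Pc\sum Z_n+\Pc F,\qquad i\partial_tZ_n=\om_n(0)Z_n+Y_n,\\
\norm F_{W^{1,6/5}}+\sum\norm{Y_n}_{X_a}\le C\e^2(\norm\eta_{W^{1,6}}+\mathfrak r).
\end{gather*}
Work on a finite interval $[0,t_0]$, and let $\mathcal M=\e+\norm{\mathfrak r}_{L^2(0,t_0)}$. By \eqref{str}, $\norm\eta_{L^2W^{1,6}}\le C\mathcal M$. So $F$ and $Y_n$ are $O(\e^2\mathcal M)$ in $L^2_t$.

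The function $g=\eta+\sum\mathbf R_nZ_n$ satisfies
\[
g(t)=e^{-itH_0}g(0)-i\int_0^te^{-i(t-t')H_0}\Big(\Pc F+\sum\mathbf R_nY_n\Big)(t')\,dt' .
\]
By \eqref{str} and \eqref{sing}, $\norm{\jb x^{-\sigma}g}_{L^2L^2}\le C(\e+\e^2\mathcal M)$. Next,
\[
\frac12\frac d{dt}\norm\eta_2^2=\sum_{n,n'}\Im(Z_{n'},\mathbf R_nZ_n)+\sum_n\Im(g,Z_n)+\Im(\eta,F).
\]
By \eqref{coer}, the terms with $n=n'$ add up to at least $c\,\mathfrak r^2$. For $n\ne n'$,
\[
\frac d{dt}(Z_{n'},\mathbf R_nZ_n)=i(n'-n)e_{01}(Z_{n'},\mathbf R_nZ_n)+O\Big(\mathfrak r\sum_j\norm{Y_j}_{X_a}\Big),
\]
so these terms have time integral $O(\e^2+\e^2\mathcal M^2)$. Integrating the mass identity gives
\[
\mathcal M^2\le C(\e^2+\e\mathcal M+\e^2\mathcal M^2).
\]
For small $\e$ we obtain $\mathcal M\le C\e$, uniformly in $t_0$.

The function $\mathfrak r(z(t))$ is square integrable and Lipschitz, so it tends to zero. Also $(i\partial_t+\Delta)\eta\in L^2W^{1,6/5}$ on $[0,\infty)$. The free Strichartz estimate gives $\eta_+$. \epf

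\noindent{\bf Proof of Theorem \ref{main}.} Let $Q=\Phi(z^*)$, where $z^*_j\ne0$ is small and $z^*_{j'}=0$, with $\{j,j'\}=\{0,1\}$. By Theorem \ref{profile} (3), some $Z_n$ has a nonzero Taylor term of degree less than $K$. Write $R_n=I_{j'}^d\tilde R$ with $d$ maximal. Then $z^{[n]}I_{j'}^d$ has degree at most $K-1$ in $(z_{j'},\bar z_{j'})$. The restriction of $\tilde R$ to $I_{j'}=0$ is a nonzero analytic function of $I_j$. So it has no zero for small $I_j>0$; this determines $M_0$. Near the circle $e^{i\theta}z^*$ we therefore have
\[
\mathfrak r(z)\ge c(Q)|z_{j'}|^{K-1},\qquad\norm{T(z)}_{X_a}\le C|z_{j'}|^K .
\]

Suppose that $\mathrm{dist}(\psi(t),Q)$ stays sufficiently small for $t\ge0$. Then Proposition \ref{dyn} applies, and $z_{j'}(t)\to0$. The free wave tends weakly to zero. By conservation of mass, $\norm{\Phi(z(t))}_2$ converges, and hence so does $|z_j(t)|$. This proves \eqref{asymp}, with $Q_+$ on the same branch as $Q$.

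Small ground states are orbitally stable \cite{RW,GSS}. Indeed, the operators $H_0-E+\la Q^2$ and $H_0-E+3\la Q^2$ are at least $e_{01}/2$ on $Q^\perp$, which gives the usual coercivity of the energy at fixed mass. This proves (1).

Let $Q$ be an excited state. From \eqref{asymp} and the conservation laws,
\[
\norm{\psi_0}_2^2=\norm{Q_+}_2^2+\norm{\eta_+}_2^2,\qquad\mathcal H[\psi_0]=\mathcal H[Q_+]+\tfrac12\norm{\nabla\eta_+}_2^2 .
\]
Since $h_1'=E/2<0$, this gives \eqref{above}. Finally, let $\tilde\phi_0$ be the real normalized lowest eigenfunction of $H_0+\la Q^2$. Its eigenvalue $\tilde e_0$ is less than $E$. For $\psi_0=Q+i\delta'\tilde\phi_0$,
\[
\mathcal H[\psi_0]-h_1(\norm{\psi_0}_2^2)=\tfrac12(\tilde e_0-E)\delta'^2+O(\delta'^4)<0
\]
for all small $\delta'\ne0$. This proves (2). \epf

\section{Appendix: The coefficient of the singularity}

Consider the formal system \eqref{far}, where $k^2=m_0^2-2\ka^2$. We write $O(r^{-2})\sP^b\sQ^c$ for a series with the same exponential as $\sP^b\sQ^c$ and powers $r^{-j}$, $j\ge b+c+2$.

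\begin{lemma}\label{oned}
Let $B\ge4$ be even. Near a point where $\ka\ne0$ and $ik=m_0+B\ka$, there are holomorphic functions $g_B$ and $\Omega$ of the parameters such that the part of degree $B$ of
\[
-\Psi^2(f+2g)-(-\Delta-k^2)(g_B\sP^B\sQ)
\]
equals $(\Omega r^{-1}+O(r^{-2}))\sP^B\sQ$. At that point $\Omega\ne0$.
\end{lemma}

\pf By scaling we take $\ka=1$, and we write $\alpha=m_0$, $\beta=ik$. Then $\alpha^2+\beta^2=2$. At the given point $\beta=\alpha+B$, so $\alpha$ and $\beta$ are not real. For $c=0,1$ and $\sigma=b+c\alpha$,
\[
\Delta(\sP^b\sQ^c)=\big(\sigma^2+2\sigma(b+c-1)r^{-1}+O(r^{-2})\big)\sP^b\sQ^c .
\]
By induction on the degree, each part of $\Psi,f,g$ has the form $(a+a'r^{-1}+O(r^{-2}))\sP^b\sQ^c$ with constants $a,a'$.

To compute these constants, replace $\sP$ by $2\sqrt2\,e^{-x}$, $\sQ$ by $(1+\alpha)^2e^{-\alpha x}$, and $r^{-1}$ by a constant $\e$. The constants are then the coefficients, modulo $\e^2$, of the series solution of
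\begin{align*}
\Psi''+2\e(\Psi''+\Psi')&=\Psi+\Psi^3,\\
v''+2\e(v''+\alpha v')&=\mathrm{diag}(\alpha^2,\beta^2)v+\Psi^2\bM v,\qquad v=(f,g).
\end{align*}
Put $\mathsf c=\coth x$ and $\mathsf s=\sinh^{-2}x=\mathsf c^2-1$. Direct substitution shows that $\Psi=\Psi_0+\e\Psi_1$, where
\[
\Psi_0=\frac{\sqrt2}{\sinh x},\qquad\Psi_1=\Big(\frac{e^{-2x}}6+\frac23\Big)\Psi_0'+\frac23\Psi_0 .
\]
Note that $\Psi_1$ has no term $e^{-x}$. Thus $\Psi^2=W_0+\e W_1$, with
\[
W_0=2\mathsf s,\qquad W_1=\Big(\frac{e^{-2x}}6+\frac23\Big)W_0'+\frac43W_0 .
\]
Let $\mathcal L=\partial_x^2-\mathrm{diag}(\alpha^2,\beta^2)-W_0\bM$. It annihilates
\[
v_0=e^{-\alpha x}\big((\mathsf c+\alpha)^2,\ \mathsf s\big)\qquad\text{and}\qquad\tilde v=e^{\beta x}\big(\mathsf s,\ (\mathsf c-\beta)^2\big).
\]
These are the squared eigenfunctions of the integrable equation on the line \cite K. They can be checked using $\mathsf c'=-\mathsf s$ and $\mathsf s'=-2\mathsf{cs}$.

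The function $v_0$ solves the system with $\e=0$ in all degrees, also when $\beta=\alpha+B$. We define $g_B$ by the part of degree $B$ of its second component. This removes the term of order $\e^0$. At order $\e$ the equation is
\[
\mathcal Lv_1=S,\qquad S=W_1\bM v_0-2\hat v',\qquad\hat v=v_0'+\alpha v_0 .
\]
Now let $\beta=\alpha+B$. We solve the first component up to degree $B$ and the second up to degree $B-2$. Then
\[
S-\mathcal Lv_1=e^{-\beta x}\big((0,\Omega')+O(e^{-2x})\big),
\]
and $\Omega$ is a nonzero multiple of $\Omega'$. The product $\tilde v\cdot\mathcal Lv_1$ is the derivative of a Laurent series in $y=e^{-2x}$, so it has no constant term. Hence $(1-\beta)^2\Omega'$ is the constant term of $\tilde v\cdot S$ at $y=0$.

The function $\tilde v\cdot S$ is rational in $y$. Its only poles are $0$ and $1$, and it vanishes at infinity. Since $dy/y=-2\,dx$, the residue theorem gives
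\[
(1-\beta)^2\Omega'=2\mathop{\rm Res}_{x=0}\ \tilde v\cdot S .
\]
From $\mathcal L\hat v=W_0'\bM v_0$ we get
\[
S=U\bM v_0-\mathcal L\big((x-\tfrac56)\hat v\big),\qquad U=W_1+(x-\tfrac56)W_0' .
\]
The product of $\tilde v$ with the second term is a derivative, so it has no residue. Using $\alpha\beta=1-B^2/2$, we find
\begin{align*}
U&=-\frac4{3x}-\frac49x+\frac8{15}x^2+\frac4{135}x^3+O(x^4),\\
\tilde v\cdot\bM v_0&=e^{Bx}\Big(6\mathsf s^2+8\mathsf s-6B\mathsf{cs}+B^2(\mathsf c^2+\mathsf s)-B^3\mathsf c+\frac{B^4}4\Big)\\
&=\frac6{x^4}+\frac{4-B^2}{x^2}+\frac{4B-B^3}x-\frac{B^4}2+\frac{7B^2}3-\frac65+O(x).
\end{align*}
The residue of their product is $\frac23B^2(B^2-4)$. Therefore
\[
(1-\beta)^2\Omega'=\tfrac43B^2(B^2-4)\ne0 .
\]
\epf

\begin{thebibliography}{BMW}
\small

\bibitem[A]{A} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

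\bibitem[Ak]{Ak} S. O. Aks, Proof that scattering implies production in quantum field theory, J. Math. Phys. 6 (1965), 516--532.

\bibitem[BMW]{BMW} B. Birnir, H. P. McKean and A. Weinstein, The rigidity of sine-Gordon breathers, Comm. Pure Appl. Math. 47 (1994), 1043--1051.

\bibitem[BP]{BP} V. S. Buslaev and G. S. Perelman, On the stability of solitary waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. (2) 164 (1995), 75--98.

\bibitem[C1]{C1} S. Cuccagna, On instability of excited states of the nonlinear Schr\"odinger equation, Physica D 238 (2009), 38--54.

\bibitem[C2]{C2} S. Cuccagna, The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states, Comm. Math. Phys. 305 (2011), 279--331.

\bibitem[CM1]{CM1} S. Cuccagna and M. Maeda, On small energy stabilization in the NLS with a trapping potential, Anal. PDE 8 (2015), 1289--1349.

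\bibitem[CM2]{CM2} S. Cuccagna and M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, Ann. PDE 7 (2021); arXiv:2004.01366.

\bibitem[CM3]{CM3} S. Cuccagna and M. Maeda, A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II, Discrete Contin. Dyn. Syst. Ser. S 14 (2021), 1693--1716.

\bibitem[CM4]{CM4} S. Cuccagna and M. Maeda, On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule, arXiv:2405.11763.

\bibitem[D]{D} J. Denzler, Nonpersistence of breather families for the perturbed sine Gordon equation, Comm. Math. Phys. 158 (1993), 397--430.

\bibitem[GS]{GS} Z. Gang and I. M. Sigal, Relaxation of solitons in nonlinear Schr\"odinger equations with potential, Adv. Math. 216 (2007), 443--490.

\bibitem[GSS]{GSS} M. Grillakis, J. Shatah and W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987), 160--197.

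\bibitem[GR]{GR} R. C. Gunning and H. Rossi, {\it Analytic Functions of Several Complex Variables}, Prentice-Hall, 1965.

\bibitem[GNT]{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves, Int. Math. Res. Not. (2004), 3559--3584.

\bibitem[H]{H} W. Hunziker, Distortion analyticity and molecular resonance curves, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 45 (1986), 339--358.

\bibitem[K]{K} D. J. Kaup, Closure of the squared Zakharov--Shabat eigenstates, J. Math. Anal. Appl. 54 (1976), 849--864.

\bibitem[KT]{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998), 955--980.

\bibitem[KKS]{KKS} A. I. Komech, E. A. Kopylova and D. Stuart, On asymptotic stability of solitons for nonlinear Schr\"odinger equation, arXiv:0807.1878.

\bibitem[M]{M} Y. Martel, Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation, Invent. Math. 237 (2024).

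\bibitem[RW]{RW} H. A. Rose and M. I. Weinstein, On the bound states of the nonlinear Schr\"odinger equation with a linear potential, Physica D 30 (1988), 207--218.

\bibitem[S]{S} I. M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Comm. Math. Phys. 153 (1993), 297--320.

\bibitem[SW1]{SW1} A. Soffer and M. I. Weinstein, Multichannel nonlinear scattering for nonintegrable equations, Comm. Math. Phys. 133 (1990), 119--146.

\bibitem[SW2]{SW2} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999), 9--74.

\bibitem[SW3]{SW3} A. Soffer and M. I. Weinstein, Selection of the ground state for nonlinear Schr\"odinger equations, Rev. Math. Phys. 16 (2004), 977--1071.

\bibitem[TY1]{TY1} T.-P. Tsai and H.-T. Yau, Asymptotic dynamics of nonlinear Schr\"odinger equations: resonance-dominated and dispersion-dominated solutions, Comm. Pure Appl. Math. 55 (2002), 153--216.

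\bibitem[TY2]{TY2} T.-P. Tsai and H.-T. Yau, Relaxation of excited states in nonlinear Schr\"odinger equations, Int. Math. Res. Not. (2002), 1629--1673.

\bibitem[TY3]{TY3} T.-P. Tsai and H.-T. Yau, Stable directions for excited states of nonlinear Schr\"odinger equations, Comm. Partial Differential Equations 27 (2002), 2363--2402.

\bibitem[TY4]{TY4} T.-P. Tsai and H.-T. Yau, Classification of asymptotic profiles for nonlinear Schr\"odinger equations with small initial data, Adv. Theor. Math. Phys. 6 (2002), 107--139.

\bibitem[Y]{Y} K. Yajima, The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators, J. Math. Soc. Japan 47 (1995), 551--581.

\end{thebibliography}

\end{document}
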